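# Almost first-order convergence of monotone schemes for convex Hamilton–Jacobi equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the maximum-norm error of monotone approximations to first-order Hamilton–Jacobi equations. For Hamiltonians that are strongly convex in the gradient, we show that the Crandall–Lions rate $h^{1/2}$ improves to $h|\log h|$. This holds in every dimension, on unstructured meshes and for arbitrary Lipschitz data. The same rate is obtained for Dirichlet problems on arbitrary bounded domains, which covers the fast marching method. For semiconcave data and spatially homogeneous Hamiltonians, the error is of order $h$ in every $\ell^p$-norm with $p<\infty$. Examples show that the logarithm is necessary in the maximum norm and that the convexity assumption cannot be dropped. The proofs use Cole–Hopf superpositions of smooth solutions as barriers for the scheme.

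## 1 Introduction

Our subject is the error that arises when the Hamilton–Jacobi equation

$$u_t+H(x,Du)=0,\qquad u(0,\cdot)=g \tag{1.1}$$

on $\mathbb R^d$ is solved by a monotone scheme with mesh size $h$. To fix ideas, the reader can keep in mind the Lax–Friedrichs scheme

$$u_h(t+\Delta t,x)=\frac1{2d}\sum_{i,\pm}u_h(t,x\pm he_i)-\Delta t\,H\big(x,D_hu_h(t,x)\big) \tag{1.2}$$

on $h\mathbb Z^d$, in which $D_h$ is the central difference and $\Delta t=\lambda h$. We are concerned with Hamiltonians that satisfy $D_p^2H>0$ and with data $g$ that are merely Lipschitz.

Our main result is the estimate

$$\|u_h-u\|_{\infty}\le C\,h|\log h| \tag{1.3}$$

on bounded time intervals. It uses only the monotonicity and first-order consistency of the scheme, and assumes nothing about the singular set of $u$. We also establish (1.3) for stationary problems such as the eikonal equation $|Du|=f(x)$.

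**Numerical background.** Monotone schemes are the standard way to compute viscosity solutions in optimal control, front propagation and geometrical optics [3]. Crandall and Lions [11] proved in 1984 that they converge at the rate $h^{1/2}$. Their estimate was extended to general Hamiltonians [25], unstructured meshes [1, 17] and eikonal boundary value problems [12]. The last class includes the upwind scheme of Rouy and Tourin [23], which underlies the fast marching and fast sweeping methods [24, 26, 27].

**Motivation.** The exponent $1/2$ is optimal for linear transport. For convex problems, however, computations typically show errors of order $h$ or $h|\log h|$.

Several results explain part of this gap. Semiconcavity yields the one-sided bound $u_h\le u+Ch$; see e.g. [7]. Lin and Tadmor [19] proved first-order convergence in $L^1$ for semiconcave-stable approximations. Basti and Camilli [4] derived $L^p$-rates by interpolation, which deteriorate to $h^{1/2}$ as $p\to\infty$. Zhao [27] obtained (1.3) for the Euclidean distance to a point, together with the upper bound for more general sets.

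What is missing is a lower bound for $u_h$ near the kinks of $u$, where the truncation error is of order one. To our knowledge, $h^{1/2}$ has remained the best two-sided estimate in the maximum norm for general monotone schemes with stencils of width $O(h)$.

**Vanishing viscosity.** The closest earlier results concern the continuous approximation $u_t+H(x,Du)=\varepsilon\Delta u$. After work of Qian, Sprekeler, Tran and Yu [22] on the quadratic case, the rate $\varepsilon|\log\varepsilon|$ was proved for uniformly convex Hamiltonians by Chaintron and Daudin [9] and by Cirant and Goffi [10]. Their arguments use integral estimates for a dual Fokker–Planck equation. A general scheme has no such structure: it need not be differentiable, translation invariant or semiconcavity preserving. Our argument is pointwise and contains the vanishing viscosity rate as a special case.

**Cole–Hopf barriers.** The idea that we exploit comes from the study of curved lattice fronts by Jukić and Hupkes [16], which builds on the PDE analysis of Matano and Nara [20]. They replace the true motion of an interface by the surrogate

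$$\dot\theta_l=\beta^{-1}\sum_k a_k\big(e^{\beta(\theta_{l+k}-\theta_l)}-1\big)+c, \tag{1.4}$$

which is linear in $e^{\beta\theta}$. The exponent $\beta$ is tuned so that the quadratic terms of (1.4) cancel those generated by the lattice. The remaining residual is absorbed by a time-dependent shift $Z(t)$, which produces super- and sub-solutions. See [13] for a related use of the transformation in systems.

No exponent can match an arbitrary scheme exactly. In our problem, however, it suffices that the quadratic terms *dominate*. We write $u$, up to $O(h)$, as the minimum of a family of smooth solutions $\psi_j$ and superpose these in the Cole–Hopf variable:

$$w=-\eta\log\sum_j e^{-\psi_j/\eta}.$$

Let $\mathcal V$ be the variance of the gradients $D\psi_j$ under the weights $e^{(w-\psi_j)/\eta}$. Strong convexity gives $w_t+H(x,Dw)\le-c\mathcal V$. On the other hand, the truncation error of $w$ is at most $C(h/\eta)\mathcal V$ plus the average truncation error of the $\psi_j$. If $\eta$ is a large multiple of $h$, only the latter survives. It decays like $h/t$ and is absorbed by a logarithmic shift $Z(t)$. Locally only a power of $1/h$ terms contribute to the sum, so $w$ stays within $O(h|\log h|)$ of $u$.

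Such superpositions go back to Hopf [15] and Lax [18]. Exponential mixtures of planes also appear as barriers for travelling fronts in [14, 21].

**Outlook.** We do not treat obstacles or state constraints. When $D_p^2H$ degenerates we show that (1.3) fails, but we do not determine the optimal rate. For non-monotone schemes we refer to the recent convergence theory in [5].

**Organization.** The results are stated in §2. The smooth solutions $\psi_j$ are built in §3 and superposed in §4. We treat evolution problems in §5 and boundary value problems in §6, and give the examples in §7.

## 2 Main results

We write $D$ for the spatial gradient and $\nabla=(\partial_t,D)$. Fix constants $0<L<R$ and $K\ge1$. Our basic assumption only involves gradients of size at most $R$.

**(HH)** The function $H$ is $C^2$-smooth on $\mathbb R^d\times\overline B_R$, where it is bounded together with its derivatives up to order two. In addition, $D_p^2H\ge\theta I$ on this set for some $\theta>0$.

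All statements are understood to hold for $0<h\le h_0$. The constants $h_0$, $c$ and $C$ depend only on $d$, $H$ and the constants in the hypotheses.

### 2.1 Evolution problems

**(H0)** The function $u$ is a Lipschitz viscosity solution of (1.1) on $[0,T]\times\mathbb R^d$ with $|Du|\le L$.

For $z=(t,x)$ we introduce the stencil and the truncation error

$$Q_z=\{(s,y):(t-Kh)_+\le s\le t,\ |y-x|\le Kh\},\qquad \mathcal E_z[\varphi]=Kh\Big(1+\sup_{Q_z}|\nabla^2\varphi|\Big).$$

We describe the scheme through a single property of its solution, in the spirit of [3, 6].

**(HS)₁** The set of nodes $\mathcal G\subset[0,T]\times\mathbb R^d$ is closed, $u_h:\mathcal G\to\mathbb R$ is continuous and $u_h-u$ is bounded. Consider any node $z=(t,x)$ with $t>0$ and any $\varphi\in C^2(Q_z)$ with $|D\varphi|\le R$.

- If $u_h-\varphi$ attains its minimum over $\mathcal G\cap Q_z$ at $z$, then $\varphi_t+H(x,D\varphi)\ge-\mathcal E_z[\varphi]$ at $z$.
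- If it attains its maximum there, then $\varphi_t+H(x,D\varphi)\le\mathcal E_z[\varphi]$ at $z$.

To see where this comes from, suppose that $S_h[u_h]=0$ for a scheme with the following two properties.

- *Monotonicity.* The value $S_h[v](z)$ depends only on the nodes in $Q_z$, is unchanged when a constant is added to $v$, and is nonincreasing in the values at nodes other than $z$.
- *Consistency.* We have $|S_h[\varphi]-\varphi_t-H(x,D\varphi)|\le\mathcal E_z[\varphi]$ at $z$.

At a minimum of $u_h-\varphi$ we then have $0=S_h[u_h](z)\le S_h[\varphi](z)$, which gives the first inequality. The second is symmetric.

This covers the differenced schemes of [11], such as those of Lax–Friedrichs and Godunov, as well as implicit and semi-discrete variants and monotone schemes on shape-regular meshes. Monotonicity is only needed on a range of difference quotients that contains those of $u_h$ and of the test functions. Vanishing viscosity corresponds to $\mathcal G=[0,T]\times\mathbb R^d$.

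**Theorem 2.1** (see §5). *Assume that (HH), (H0) and (HS)₁ hold. Then*

$$\sup_{\mathcal G}|u_h-u|\le\sup_{\mathcal G\cap\{t=0\}}|u_h-g|+Ch|\log h|.$$

For semiconcave data, the logarithm is only visible on a very small fraction of the nodes.

**Theorem 2.2** (see §5). *Assume in addition that $H=H(p)$, that $g-\frac\Lambda2|x|^2$ is concave for some $\Lambda\ge0$, and that $|u_h-g|\le Kh$ at $t=0$. Then $u_h\le u+Ch$ on $\mathcal G$. Moreover, for every set $\mathcal N$ of nodes that share the same time, lie in a unit ball and are $h/K$-separated, we have*

$$h^d\sum_{\mathcal N}\exp\big(c\,|u_h-u|/h\big)\le C.$$

*In particular, $\big(h^d\sum_{\mathcal N}|u_h-u|^p\big)^{1/p}\le Cph$ for all $1\le p<\infty$.*

### 2.2 Boundary value problems

We now consider $H(x,Du)=0$ in a bounded open set $\Omega\subset\mathbb R^d$. No regularity of $\partial\Omega$ is required, so point sources are allowed. Constants may now also depend on the diameter of $\Omega$.

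**(HΩ)** We have $H(x,0)\le-c_0<0$, and $H(x,p)\ge0$ for $L\le|p|\le R$. The function $u$ is $L$-Lipschitz on $\mathbb R^d$, satisfies $H(x,Du)\le0$ almost everywhere on $\mathbb R^d$, and is a viscosity solution of $H(x,Du)=0$ in $\Omega$.

The global inequality is a compatibility condition on the boundary data. It holds automatically if $u$ vanishes outside $\Omega$. We write $Q_x=\overline B_{Kh}(x)$ and $\mathcal E_x[\varphi]=Kh(1+\sup_{Q_x}|D^2\varphi|)$.

**(HS)₂** The set of nodes $\mathcal G\subset\mathbb R^d$ is compact and lies within distance one of $\Omega$, and $u_h:\mathcal G\to\mathbb R$ is continuous. At every node $x$ with $\operatorname{dist}(x,\Omega^c)>Kh$, the two implications of (HS)₁ hold with $Q_x$ and $\mathcal E_x$ and without the term $\varphi_t$.

**Theorem 2.3** (see §6). *Assume that (HH), (HΩ) and (HS)₂ hold. Then there is a constant $K_1\ge K$, independent of $h$, such that*

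$$\max_{\mathcal G}|u_h-u|\le E+Ch|\log h|,$$

*where $E$ is the largest value of $|u_h-u|$ on the boundary layer $\{x\in\mathcal G:\operatorname{dist}(x,\Omega^c)\le K_1h\}$.*

**Corollary 2.4** (see §6). *Let $f\in C^2(\mathbb R^d)$ be bounded with its first two derivatives, with $\inf f>0$. Let $u$ be the distance to $\Omega^c$ in the metric $f(x)|dx|$. Let $u_h:h\mathbb Z^d\to\mathbb R$ be the fast marching solution, which vanishes where $\operatorname{dist}(x,\Omega^c)\le\sqrt d\,h$ and elsewhere satisfies*

$$\sum_{i=1}^d\max\{0,\ u_h(x)-u_h(x+he_i),\ u_h(x)-u_h(x-he_i)\}^2=h^2f(x)^2. \tag{2.1}$$

*Then $|u_h-u|\le Ch|\log h|$ on $h\mathbb Z^d$.*

### 2.3 Optimality

Lax's scheme [18]

$$u_h(t+h,x)=-h\log\Big(\tfrac12e^{-u_h(t,x+h)/h}+\tfrac12e^{-u_h(t,x-h)/h}\Big) \tag{2.2}$$

is a time-discrete relative of (1.4). It is monotone and consistent with $H(p)=\log\cosh p$, so Theorem 2.1 applies to it.

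**Proposition 2.5** (see §7). *Consider (2.2) with $1/h\in\mathbb N$ and exact initial values. Then*

$$u_h(1,0)-u(1,0)=\pm\tfrac12h|\log h|+O(h),$$

*with the plus sign for $g(x)=|x|$ and the minus sign for a suitable $g\in C_c^\infty(\mathbb R)$.*

**Proposition 2.6** (see §7). *Let $H=H(p)$ be $C^3$-smooth and consider (1.2) with $\lambda d\sup|DH|\le\frac12$ and exact initial values. Suppose that $e\cdot D^2H(p_0)e=0$ for some $|p_0|<L$ and $|e|=1$. Then for each small $h$ there is a smooth $g$ with $|Dg|\le L$ for which the error on $[0,1]$ is at least $ch^{3/4}$.*

A Hessian without such null directions is definite, and the concave case reduces to the convex one through $u\mapsto-u$. For the Lax–Friedrichs scheme we hence obtain a dichotomy. The worst-case error over $L$-Lipschitz data is $O(h|\log h|)$ if $D^2H$ is definite on $\overline B_L$, and at least $ch^{3/4}$ if definiteness fails somewhere in $B_L$.

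## 3 Smooth branches

Here we construct the classical solutions from which all our barriers are assembled. We fix constants

$$L<L_1<L_2<R,\qquad \rho=8K^2h.$$

We use two standard facts [2] about Lipschitz functions with spatial gradients bounded by $R$.

- *Comparison.* A viscosity subsolution of (1.1) lies below a supersolution if it does so on the parabolic boundary. This holds on $\mathbb R^d$ and on bounded open sets.
- *Convexity.* A function is a viscosity subsolution if and only if it satisfies the inequality almost everywhere. In particular, a locally finite minimum of classical solutions is a subsolution.

**Lemma 3.1.** *There exist $t_*\in(0,1]$ and $C>0$ so that the following holds for all $r\in(0,1]$. If $\phi\in C^2(\mathbb R^d)$ satisfies $|D\phi|\le L_1$ and $0\le D^2\phi\le(L_1/r)I$, then (1.1) has a $C^2$-solution $\psi$ on $[0,t_*]\times\mathbb R^d$ with $\psi(0,\cdot)=\phi$ and*

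$$|D\psi|\le L_2,\qquad|\psi_t|\le C,\qquad|\nabla^2\psi|\le\frac{C}{t+r}.$$

*If $H=H(p)$, then $\psi$ exists for all $t\ge0$, with $|D\psi|\le L_1$ and $|\nabla^2\psi|\le C/r$.*

*Proof.* Solve $\dot X=H_p$, $\dot P=-H_x$ with $X(0)=y$ and $P(0)=D\phi(y)$. For small $t_*$ we have $|P|\le L_2$ on $[0,t_*]$. Along this trajectory, consider the symmetric solution of

$$\dot N=-NH_{pp}N-NH_{px}-H_{xp}N-H_{xx},\qquad N(0)=D^2\phi(y).$$

If $e$ is a unit eigenvector of $N$ with eigenvalue $m$, then (HH) gives

$$-C_0(1+m^2)\le e\cdot\dot Ne\le C_0-\tfrac\theta2m^2.$$

We apply this at a hypothetical first time of contact. The left inequality shows that the smallest eigenvalue cannot reach $-\frac12-3C_0t$ while $t\le1/(6C_0)$. The right inequality shows that the largest eigenvalue cannot reach $C/(t+r)$ while $t\le1$, provided that $C$ is large. After decreasing $t_*$, the matrix $N$ hence exists on $[0,t_*]$ and satisfies $|N|\le C/(t+r)$.

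The linearized characteristic equations now give $\partial_yP=N\partial_yX$ and $\frac{d}{dt}\partial_yX=(H_{px}+H_{pp}N)\partial_yX$. Thus $y\mapsto X(t)$ is a local diffeomorphism at a bounded distance from the identity, and therefore a global one. The method of characteristics [8] yields a $C^2$-solution with $D\psi(t,X)=P$ and $D^2\psi(t,X)=N$. The time derivatives are bounded by differentiating (1.1).

If $H=H(p)$, then $P$ is constant and $N=N_0(I+tH_{pp}N_0)^{-1}$ with $N_0=N(0)$. Hence $0\le N\le N_0$ for all $t\ge0$. ∎

We write $\psi^y$ for the solution that starts from the rounded cone

$$\phi^y(x)=L_1\sqrt{|x-y|^2+\rho^2}.$$

Lemma 3.1 applies with $r=\rho$ and gives, for $0\le t\le t_*$,

$$|\nabla^2\psi^y|\le\frac C{t+\rho},\qquad \psi^y(t,x)\le L_1|x-y|+C(t+h). \tag{3.1}$$

## 4 Construction of the Cole–Hopf barrier

The aim of this section is to show that superposition does not increase the truncation error, no matter how the branches cross. Let $Q$ be one of the stencils $Q_z$ or $Q_x$. Consider a measure space $(J,\mu)$ and a measurable family $(\psi_j)_{j\in J}$ in $C^2(Q)$. We define

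$$w=-\eta\log\int_Je^{-\psi_j/\eta}\,d\mu(j), \tag{4.1}$$

assuming that the integral is positive and finite. The brackets $\langle\cdot\rangle$ denote averages with respect to the probability measure $e^{(w-\psi_j)/\eta}\mu$, evaluated at the base point $z$ or $x$ of the stencil.

**Proposition 4.1.** *Assume (HH) and fix $A>0$. There exist $M\ge1$ and $C>0$ so that the following holds with $\eta=Mh$. Suppose that $|D\psi_j|\le L_2$ and that all second derivatives of $\psi_j$ on $Q$ are bounded in operator norm by $m_j\le A/h$.*

*(i) If $Q=Q_z$ and every $\psi_j$ solves (1.1), then at $z$ we have*

$$w_t+H(x,Dw)+\mathcal E_z[w]\le Ch\big(1+\langle m_j\rangle\big).$$

*(ii) If $Q=Q_x$, then at $x$ we have*

$$H(x,Dw)+\mathcal E_x[w]\le\langle H(x,D\psi_j)\rangle+Ch\big(1+\langle m_j\rangle\big).$$

*In both cases $w\in C^2(Q)$ and $|Dw|\le L_2$.*

The truncation error involves the Hessian of $w$ on the whole stencil, so we first control it by quantities at the base point. In the next lemma $\nabla$ is the gradient in all the variables of $Q$, and $z$ is the base point.

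**Lemma 4.2.** *In either setting of Proposition 4.1, we have for all $\eta\ge h$ and every vector $q$*

$$\sup_Q|\nabla^2w|\le C\langle m_j\rangle+\frac C\eta\big\langle|\nabla\psi_j(z)-q|^2\big\rangle,$$

*where $C$ does not depend on $\eta$ or $q$.*

*Proof.* The first and second derivatives of the $\psi_j$ are uniformly bounded, so we may differentiate under the integral. Writing $\pi_\zeta=e^{(w(\zeta)-\psi_j(\zeta))/\eta}\mu$ for $\zeta\in Q$, we find

$$\nabla w=\int\nabla\psi_j\,d\pi_\zeta,\qquad\nabla^2w=\int\nabla^2\psi_j\,d\pi_\zeta-\frac1\eta\operatorname{Cov}_{\pi_\zeta}(\nabla\psi_j). \tag{4.2}$$

The norm of the covariance matrix is at most $\int|\nabla\psi_j(\zeta)-q|^2d\pi_\zeta$.

The diameter of $Q$ is at most $3Kh$, while $|\nabla\psi_j|\le C$ and $\eta\ge h$. Hence $\pi_\zeta\le C\pi_z$. In addition,

$$|\nabla\psi_j(\zeta)-\nabla\psi_j(z)|^2\le9K^2h^2m_j^2\le9K^2A\,\eta\,m_j.$$

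Inserting these two bounds into (4.2) completes the proof. ∎

*Proof of Proposition 4.1.* Write $p_j=D\psi_j$ and $\bar p=\langle p_j\rangle=Dw$ at the base point, and set $\mathcal V=\langle|p_j-\bar p|^2\rangle$. Averaging the Taylor expansion of $H(x,\cdot)$ around $\bar p$ gives

$$H(x,\bar p)\le\langle H(x,p_j)\rangle-\tfrac\theta2\mathcal V. \tag{4.3}$$

In case (ii) we apply Lemma 4.2 with $q=\bar p$. In case (i) we take $q=(-H(x,\bar p),\bar p)$ and note that $\nabla\psi_j=(-H(x,p_j),p_j)$, so that $|\nabla\psi_j-q|\le C|p_j-\bar p|$. In both cases the truncation error satisfies

$$\mathcal E[w]\le Ch\big(1+\langle m_j\rangle\big)+\frac CM\mathcal V.$$

We choose $M$ so that $C/M\le\theta/2$ and add this to (4.3), which proves (ii). For (i) we also use $w_t=-\langle H(x,p_j)\rangle$. ∎

## 5 Error bounds for evolution problems

Theorems 2.1 and 2.2 both follow from one comparison result on a slab $[s,s']\times\mathbb R^d$ with $[s,s']\subset[0,T]$. If $s=0$, we call a node *initial* when $t=0$. If $s>0$, we call it initial when $s\le t\le s+Kh$. The stencil of every other node in the slab is contained in the slab. Let $E$ be the supremum of $|u_h-u|$ over the initial nodes.

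**Proposition 5.1.** *Assume (HH), (H0) and (HS)₁, and pick $A\ge1$ and $r\in[\rho,1]$. Let $(\psi_j)$ be a countable family of $C^2$-solutions on the slab, with centres $y_j\in\mathbb R^d$, that has the following properties.*

*(a) We have $|D\psi_j|\le L_2$ and $|\nabla^2\psi_j|\le A/(t-s+r)$.*

*(b) At time $s$ we have $\psi_j-u\ge(|x-y_j|/A-A)_+$ and $\inf_j\psi_j\le u+Ah$.*

*(c) Each unit ball contains $y_j$ for at most $n_h$ indices $j$.*

*Define $w$ by (4.1) with the counting measure and $\eta=Mh$, where $M$ is provided by Proposition 4.1. Then $w\ge u-\eta\log(Cn_h)$, and all nodes in the slab satisfy*

$$w-E-Ch\log(2/r)\ \le\ u_h\ \le\ u+E+Ch\log(2/r).$$

*The constant $C$ depends on $A$, but not on $r$ or $n_h$.*

*Proof.* By comparison we have $\psi_j\ge u$. Since the time derivatives are bounded, (b) gives

$$\psi_j-u\ge(|x-y_j|/A-C)_+ \tag{5.1}$$

throughout the slab. Together with (c), this yields $\sum_je^{(u-\psi_j)/\eta}\le Cn_h$, which is the lower bound for $w$. It also shows that $\inf_j\psi_j$ is a locally finite minimum and hence a subsolution. By comparison,

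$$w\le\inf_j\psi_j\le u+Ah. \tag{5.2}$$

Write $\tau=t-s$ and introduce the shift

$$Z(t)=C_1h\log(1+\tau/r),\qquad\dot Z(t)=\frac{C_1h}{\tau+r}.$$

Let $z=(t,x)$ be a non-initial node. Since $r\ge8K^2h$, the quantity $\tau+r$ drops by at most a factor two on $Q_z$. Therefore

$$\sup_{Q_z}|\nabla^2\psi_j|\le\frac{2A}{\tau+r}\le\frac Ah,\qquad Kh\sup_{Q_z}|\ddot Z|\le\frac{4Kh}{r}\dot Z(t)\le\frac12\dot Z(t).$$

We also have $h\le Ch/(\tau+r)$, because $\tau+r\le T+1$.

For the upper bound we take $\varphi=\psi_j+Z$. If $C_1$ is large, then

$$\varphi_t+H(x,D\varphi)-\mathcal E_z[\varphi]\ge\frac12\dot Z-\frac{Ch}{\tau+r}>0.$$

By (5.1), the function $u_h-\varphi$ attains its maximum over the nodes in the slab. By (HS)₁ it must do so at an initial node, where $u_h-\varphi\le u_h-u\le E$. Hence $u_h\le\psi_j+Z+E$ for every $j$, and (5.2) gives the claim.

For the lower bound we take $\varphi=w-Z-\alpha\sqrt{1+|x|^2}$ with $0<\alpha\le R-L_2$. Proposition 4.1(i) yields

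$$\varphi_t+H(x,D\varphi)+\mathcal E_z[\varphi]\le-\frac12\dot Z+\frac{Ch}{\tau+r}+C\alpha<0,$$

provided that $C_1$ is large and $\alpha$ is small in terms of $h$. Since $u_h-w$ is bounded, $u_h-\varphi$ attains its minimum, and it must do so at an initial node. There we have $u_h-\varphi\ge u_h-w\ge-E-Ah$ by (5.2). Sending $\alpha\downarrow0$ gives $u_h\ge w-Z-E-Ah$. ∎

### 5.1 Lipschitz data

*Proof of Theorem 2.1.* On a slab of length at most $t_*$ we use the family

$$\psi_y(t,x)=u(s,y)+\psi^y(t-s,x),\qquad y\in h\mathbb Z^d.$$

Property (a) holds with $r=\rho$ by (3.1). At time $s$ we have $\psi_y-u\ge(L_1-L)|x-y|$, while the lattice point $y$ nearest to $x$ gives $\psi_y\le u+Ch$. This is (b), and (c) holds with $n_h=Ch^{-d}$. Proposition 5.1 hence bounds the error on the slab by $E+Ch|\log h|$.

We apply this with $s=0,\ t_*/2,\ t_*,\ldots$ in turn. For small $h$ the initial nodes of each later slab lie in the preceding one, and the number of slabs does not depend on $h$. ∎

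### 5.2 Semiconcave data

To remove the logarithm we use fewer branches, with bounded Hessians. Let $\mathcal P$ be the set of pairs $(y,p)$ for which $p$ is a supergradient of $g$ at $y$. Every $y$ occurs in such a pair, and all pairs satisfy $|p|\le L$ and

$$g(x)\le g(y)+p\cdot(x-y)+\tfrac\Lambda2|x-y|^2. \tag{5.3}$$

**Lemma 5.2.** *In the setting of Theorem 2.2, there are convex functions $\phi_j\in C^2(\mathbb R^d)$ with centres $y_j$, at most $Ch^{-d/2}$ per unit ball, such that $|D\phi_j|\le L_1$, $|D^2\phi_j|\le C$ and*

$$\phi_j-g\ge c\min\{|x-y_j|^2,|x-y_j|\},\qquad\inf_j\phi_j\le g+Ch.$$

*Proof.* Let $\Phi(x)=L_1\sqrt{|x|^2+r_0^2}$, with $r_0\in(0,1]$ to be chosen independently of $h$. For $(y,p)\in\mathcal P$ we define $\xi$ by $D\Phi(\xi)=p$, so that $|\xi|\le Cr_0$, and put

$$\phi_{y,p}(x)=g(y)+\Phi(x-y+\xi)-\Phi(\xi).$$

We have $\phi_{y,p}-g\ge(L_1-L)|x-y|-Cr_0$. This proves the lower bound for $|x-y|\ge C'r_0$, where $C'$ does not depend on $r_0$. For $|x-y|\le C'r_0$, scaling shows that $D^2\phi_{y,p}\ge(c/r_0)I$. We fix $r_0$ so that $c/r_0\ge\Lambda+2$. Then (5.3) gives $\phi_{y,p}-g\ge|x-y|^2$ in this region.

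We now let $j=(y,p)$ range over a maximal $\sqrt h$-separated subset of $\mathcal P\subset\mathbb R^{2d}$. By (5.3), any two pairs satisfy $(p-p')\cdot(y-y')\le\Lambda|y-y'|^2$. The points $\zeta=(\Lambda+1)y-p$ therefore obey

$$|y-y'|\le|\zeta-\zeta'|,\qquad|p-p'|\le(\Lambda+2)|\zeta-\zeta'|.$$

They are thus $c\sqrt h$-separated in $\mathbb R^d$, which bounds the number of centres.

Finally, given $x$, pick $(x,q)\in\mathcal P$ and an index $(y,p)$ within distance $\sqrt h$ of this pair. Using (5.3) at $(x,q)$, we obtain

$$\phi_{y,p}(x)\le g(y)+p\cdot(x-y)+Ch\le g(x)+(p-q)\cdot(x-y)+Ch\le g(x)+Ch.\qquad∎$$

*Proof of Theorem 2.2.* Let $\psi_j$ be the solutions that start from $\phi_j$. By Lemma 3.1, Proposition 5.1 applies on $[0,T]$ with $r=1$. Hence

$$w-Ch\le u_h\le u+Ch. \tag{5.4}$$

Fix $j$ and $x$, and write $p=D\phi_j(x)$ and $v=DH(p)$. Along the characteristic $x+tv$, the function $\psi_j$ grows at the rate $p\cdot v-H(p)$. By convexity we have $u_t+v\cdot Du\le p\cdot v-H(p)$ almost everywhere. It follows that

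$$(u-\psi_j)(t,x+tv)\le(g-\phi_j)(x).$$

The map $x\mapsto x+t\,DH(D\phi_j(x))$ is a diffeomorphism with bounded Jacobian that moves points by a bounded distance. For every $x_0$ we may therefore estimate

$$\int_{B_2(x_0)}e^{(u-w)/\eta}\,dx=\sum_j\int_{B_2(x_0)}e^{(u-\psi_j)/\eta}\,dx\le C\sum_j\int_{B_C(x_0)}e^{(g-\phi_j)/\eta}\,dx.$$

By Lemma 5.2, each term on the right is at most $Ch^{d/2}$, and at most $Ch^{-d/2}$ centres lie within distance one of $B_C(x_0)$. The other centres contribute at most $Ch^{-d/2}e^{-c/\eta}$ in total. The integral on the left is hence bounded by a constant.

Since $u-w$ is Lipschitz and $\eta=Mh$, the integrand varies by a bounded factor on balls of radius $h$. Thus $h^d\sum_{\mathcal N}e^{(u-w)/\eta}\le C$. By (5.4) we have $|u_h-u|\le(u-w)_++Ch$, which gives the exponential bound with $c=1/M$. The $\ell^p$-bound follows from $a^p\le p^pe^a$ for $a\ge0$. ∎

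## 6 Error bounds for boundary value problems

We now treat the time variable of the branches $\psi^y$ as an auxiliary parameter $\tau\in[0,t_*]$. After adding a constant to $u$ and $u_h$, we may assume that $0\le u\le C$ within distance two of $\Omega$. Let $Y$ be the set of points of $h\mathbb Z^d$ in this region, so that $\#Y\le Ch^{-d}$. We use the quantities

$$Z(\tau)=C_1h\log(1+\tau/\rho),\qquad\sigma=M_1h|\log h|,$$

where first $C_1$ and then $M_1$ will be chosen large. Note that $Z(t_*)\le C_1h|\log h|$.

### 6.1 A smooth sub-solution

**Proposition 6.1.** *Assume (HH) and (HΩ). There is a function $w\in C^2(\mathbb R^d)$ with $|Dw|\le L_2$ such that*

$$|w-u|\le Ch|\log h|,\qquad H(x,Dw)+\mathcal E_x[w]<0$$

*at all points $x$ within distance one of $\Omega$.*

*Proof.* Put $v=(1-\sigma)u$. Convexity gives $H(x,Dv)\le-c_0\sigma$ almost everywhere on $\mathbb R^d$, so $v+c_0\sigma\tau$ is a subsolution of (1.1). Since $v(y)+\phi^y\ge v$, comparison shows that the functions

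$$\Psi_{y,\tau}(x)=v(y)+\psi^y(\tau,x)-Z(\tau)$$

satisfy

$$\Psi_{y,\tau}\ge v+c_0\sigma\tau-Z(t_*). \tag{6.1}$$

With $\eta=Mh$ as in Proposition 4.1, we define

$$w=-\eta\log\sum_{y\in Y}\int_0^{t_*}e^{-\Psi_{y,\tau}/\eta}\,\frac{d\tau}h.$$

By (6.1) we have $w\ge v-Ch|\log h|$. Keeping only the point $y$ nearest to $x$ and the interval $\tau\le h$, we see from (3.1) that $w\le v+Ch$. This proves the first claim.

Next, observe that $H(x,D\Psi_{y,\tau})=-\partial_\tau\Psi_{y,\tau}-\dot Z(\tau)$. The average of the first term can be integrated explicitly:

$$\langle-\partial_\tau\Psi_{y,\tau}\rangle=M\sum_{y\in Y}\Big[e^{(w-\Psi_{y,\tau})/\eta}\Big]_{\tau=0}^{\tau=t_*}\le Ch^{-d}\exp\Big(\frac{Ch+Z(t_*)-c_0\sigma t_*}{\eta}\Big).$$

For any given $C_1$, the right-hand side is at most $h$ once $M_1$ is large. We now apply Proposition 4.1(ii) with $m_{y,\tau}=C/(\tau+\rho)$. Since $\tau+\rho\le2$, this gives

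$$H(x,Dw)+\mathcal E_x[w]\le h+(C-C_1)\,h\Big\langle\frac1{\tau+\rho}\Big\rangle.$$

Here $C$ does not depend on $C_1$ or $M_1$, so the expression is negative for $C_1>C+2$. ∎

### 6.2 Super-solutions

For the upper bound we compare $u_h$ with one branch at a time. We assume the setting of Theorem 2.3 and refer to the nodes with $\operatorname{dist}(x,\Omega^c)\le K_1h$ as *the layer*.

**Lemma 6.2.** *If $K_1$ is large, then $u_h\le u(y)+E+\phi^y$ on $\mathcal G$ for every $y\in\partial\Omega$.*

*Proof.* The inequality holds in the layer, because $u(y)+\phi^y\ge u$. At any other node we have $|x-y|>K_1h$, and hence $|D\phi^y|\ge(L+L_1)/2$ if $K_1$ is large. Convexity and (HΩ) give $H(x,p)\ge c_0(|p|/L-1)$ for $L\le|p|\le R$. Therefore

$$H(x,D\phi^y)\ge c,\qquad\mathcal E_x[\phi^y]\le Kh+\frac{KL_1}{K_1-K}<c$$

for large $K_1$ and small $h$. By (HS)₂, the maximum of $u_h-\phi^y$ is attained in the layer. ∎

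**Lemma 6.3.** *Suppose that $a\ge u(y)+E$ and that $u_h\le a+\phi^y$ on $\mathcal G$. If $C_1$ is large, then $u_h\le a+\psi^y(\tau,\cdot)+Z(\tau)$ on $\mathcal G$ for all $\tau\in[0,t_*]$.*

*Proof.* Suppose that $u_h-a-\psi^y-Z$ has a positive maximum at $(\tau,x)\in[0,t_*]\times\mathcal G$. Then $\tau>0$. Since $u$ is a subsolution on $\mathbb R^d$, we have $u\le u(y)+\psi^y$, so $x$ does not lie in the layer. Maximality in $\tau$ gives

$$H(x,D\psi^y)=-\partial_\tau\psi^y\ge\dot Z(\tau)=\frac{C_1h}{\tau+\rho}.$$

Maximality in $x$, together with (HS)₂ and (3.1), gives $H(x,D\psi^y)\le Ch/(\tau+\rho)$. This is a contradiction for large $C_1$. ∎

### 6.3 Proof of Theorem 2.3 and Corollary 2.4

*Proof of Theorem 2.3.* Let $w$ be given by Proposition 6.1. By (HS)₂, the minimum of $u_h-w$ is attained in the layer. This proves $u_h\ge u-E-Ch|\log h|$.

For the upper bound, put $v=(1+\sigma)u$ and $m=\max_{\mathcal G}(u_h-v)$. For small $h$ the function $v$ is $L_1$-Lipschitz. By convexity it satisfies $H(x,Dv)\ge c_0\sigma$ in $\Omega$ in the viscosity sense. It suffices to show that $m\le E+c_0\sigma t_*$, so we assume the opposite.

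Let $Y'\subset\partial\Omega$ be a finite set that comes within distance $h$ of every boundary point. We define $\Psi(\tau,x)$ as the minimum of the branches

$$v(y)+m+\psi^y(\tau,x),\qquad y\in Y,$$

and

$$u(y)+E+\psi^y(\tau-s,x),\qquad y\in Y',\quad s\in h\mathbb Z\cap[0,\tau].$$

Lemma 6.3 applies to the first family by the definition of $m$, and to the second by Lemma 6.2. Hence

$$u_h\le\Psi(t_*,\cdot)+Z(t_*)\quad\text{on }\mathcal G. \tag{6.2}$$

Between consecutive multiples of $h$, the function $\Psi$ is a finite minimum of classical solutions and thus a subsolution. At the multiples of $h$ it can only jump downwards. By (3.1) we have $\Psi(0,\cdot)\le v+m+Ch$ on $\overline\Omega$. Using the most recent value of $s$, we also find

$$\Psi\le u+E+Ch\le v+m-c_0\sigma\tau+Ch\quad\text{on }[0,t_*]\times\partial\Omega.$$

The right-hand side is a supersolution of (1.1) in $\Omega$. Applying the comparison principle on successive time intervals, we conclude that

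$$\Psi(t_*,\cdot)\le v+m-c_0\sigma t_*+Ch\quad\text{on }\overline\Omega.$$

Since $m>E$ and $v\ge u$ on $\mathcal G$, the maximum $m$ is attained outside the layer, and hence in $\Omega$. Evaluating (6.2) at that node gives $c_0\sigma t_*\le Ch+Z(t_*)$. This is false for large $M_1$. ∎

*Proof of Corollary 2.4.* Take $H=|p|^2-f(x)^2$, $L=\sup f$ and $R=L+1$, so that (HH) and (HΩ) hold. Let $\mathcal G$ consist of the lattice points within distance one of $\Omega$. At all other lattice points, $u_h$ and $u$ both vanish.

The scheme (2.1) is monotone. For a test function $\varphi$, the $i$-th maximum divided by $h$ equals $|\partial_i\varphi|+O(h\sup|D^2\varphi|)$. Hence (HS)₂ holds for a suitable $K$.

It remains to bound $E$. Since $f>0$, the function $u_h$ cannot have a minimum at a node where (2.1) holds, so $u_h\ge0$. It then follows from (2.1) that the values at neighbouring nodes differ by at most $Lh$. Every point of $\Omega^c$ lies within distance $\sqrt d\,h$ of a node where $u_h=0$. Thus both $u_h$ and $u$ are $O(h)$ in the layer, and Theorem 2.3 applies with $E\le Ch$. ∎

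## 7 Lower bounds on the error

*Proof of Proposition 2.5.* Write $h=1/n$ and let $S_n$ be a simple symmetric random walk. The scheme (2.2) is linear in $e^{-u_h/h}$. Together with the Hopf–Lax formula, this gives

$$u_h(1,0)=-h\log\mathbb E\,e^{-ng(S_n/n)},\qquad u(1,0)=\min_{|v|\le1}\big(g(v)+\ell(v)\big),$$

where $\ell(v)=\frac{1+v}2\log(1+v)+\frac{1-v}2\log(1-v)\ge0$ is the Legendre transform of $H$. By Stirling's formula, $\mathbb P(S_n=nv)$ is comparable to $n^{-1/2}e^{-n\ell(v)}$, uniformly over the attainable values $|v|\le3/4$.

For $g=|x|$ we have $u(1,0)=0$, and $\mathbb E\,e^{-|S_n|}$ is comparable to $n^{-1/2}$. This gives the plus sign.

Next, take $g=-\chi\ell$ for a smooth cutoff $0\le\chi\le1$ that is supported in $(-\frac34,\frac34)$ and equals one on $[-\frac12,\frac12]$. Again $u(1,0)=0$. Each attainable $|v|\le\frac12$ contributes an amount comparable to $n^{-1/2}$ to the expectation. Each of the other values $|v|\le\frac34$ contributes at most $Cn^{-1/2}$, and the remaining values contribute at most one in total. The expectation is hence comparable to $n^{1/2}$, which gives the minus sign. ∎

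*Proof of Proposition 2.6.* Put $v=DH(p_0)$, $\xi=h^{-1/2}e$ and $a=\epsilon h^{3/4}$, where $\epsilon\in(0,1)$ is small and fixed. We choose

$$g(x)=p_0\cdot x+a\cos(\xi\cdot x),$$

which satisfies $|Dg|\le L$ for small $h$. Our assumption implies $H(p_0+se)=H(p_0)+s\,v\cdot e+O(|s|^3)$. The function

$$p_0\cdot x-H(p_0)t+a\cos\big(\xi\cdot(x-vt)\big) \tag{7.1}$$

therefore solves (1.1) up to a residual $O(\epsilon^3h^{3/4})$. By comparison, it differs from $u$ by at most $C\epsilon^3h^{3/4}$ for $t\le1$.

The linearization of (1.2) around the plane wave has the solution

$$p_0\cdot x-H(p_0)n\Delta t+a\operatorname{Re}\big(\mu^ne^{i\xi\cdot x}\big),\qquad\mu=\frac1d\sum_k\cos(h\xi_k)-i\lambda\sum_kv_k\sin(h\xi_k). \tag{7.2}$$

Our condition on $\lambda$ yields

$$|\mu|^2=1-\frac hd+\lambda^2(v\cdot e)^2h+O(h^2)\le1-\frac h{2d}.$$

The central differences of (7.2) have the form $p_0+s\,(e+O(h))$ with $|s|\le\epsilon h^{1/4}$. Hence (7.2) solves (1.2) up to a residual $C\Delta t(\epsilon^3h^{3/4}+h^{3/2})$ per step. The scheme is monotone and commutes with constants, so it is nonexpansive. Thus (7.2) differs from $u_h$ by at most $C(\epsilon^3h^{3/4}+h^{3/2})$ for $t\le1$.

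Now take $n=\lfloor1/\Delta t\rfloor$, so that $|\mu|^n\le1-c$. At time $n\Delta t$ there is a node at which the cosine in (7.1) is at least $1-Ch$. At this node

$$u-u_h\ge(c-Ch)\,\epsilon h^{3/4}-C\epsilon^3h^{3/4}-Ch^{3/2}.$$

The result follows by choosing first $\epsilon$ and then $h$ small. ∎
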